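\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\dbl}[1]{[\![#1]\!]}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Arbitrary wall laws in the Boltzmann theory]{Arbitrary wall laws in the Boltzmann theory:\\ global stability of the Maxwellian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The interaction of a gas with a wall is described by a scattering kernel, which must be nonnegative, normalized, and preserve the wall Maxwellian. We prove that these three axioms suffice for the nonlinear stability theory of the cutoff Boltzmann equation. For every such isothermal kernel, in every bounded $C^{1,1}$ domain, and for all hard and soft potentials, a small perturbation of the Maxwellian in a Gaussian-weighted $L^p$ space generates a unique global solution. It converges to equilibrium, exponentially for hard potentials and at a stretched exponential rate for soft ones. The kernel may be singular, deterministic, merely measurable or nonlocal, and it enters the estimates through a single accommodation constant. We also show that bounded solutions need not exist in this generality. In place of the $L^2$--$L^\infty$ method we use a dispersive estimate along single free flights and a Lebesgue exponent that decreases in time.
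\end{abstract}

\maketitle

\section{Introduction}

We study a dilute gas in a container $\Omega\subset\R^3$. Its distribution function $F(t,x,v)\ge0$ solves the Boltzmann equation
\begin{equation}\label{BE}
DF=Q(F,F),\qquad D:=\partial_t+v\cdot\nabla_x,
\end{equation}
where
\[
Q(F_1,F_2)(v)=\iint_{\R^3\times\mathbb S^2}B\,\big[F_1(v_*')F_2(v')-F_1(v_*)F_2(v)\big]\,d\omega\,dv_*,
\]
$v'=v+[(v_*-v)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. With $\cos\theta=\omega\cdot(v-v_*)/|v-v_*|$, we assume
\[
B=|v-v_*|^{\KK}q_0(\cos\theta),\qquad -3<\KK\le1,\qquad 0<q_0(s)=q_0(-s)\le C|s|\quad(s\ne0).
\]
Throughout, $\Omega$ is bounded, connected and of class $C^{1,1}$, with outward normal $n$. We put
\[
\gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm n(x)\cdot v>0\},\qquad d\gamma=|n(x)\cdot v|\,dS_x\,dv.
\]

The classical boundary condition of kinetic theory \cite{CIP,CL} is
\begin{equation}\label{classical}
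F(t,x,v)|n\cdot v|=\int_{n\cdot u>0}R(u\to v;x)F(t,x,u)(n\cdot u)\,du\qquad\text{on }\gamma_-.
\end{equation}
The kernel $R$ depends on the microscopic structure of the surface and is rarely known. What one does know is that it is nonnegative and normalized, and that it obeys reciprocity. Reciprocity implies that the Maxwellian at the wall temperature, which we normalize to
\[
\mu_0(v)=(2\pi)^{-3/2}e^{-|v|^2/2},
\]
satisfies \eqref{classical}. We assume nothing more. We also let $R$ be a measure, and we allow a molecule to be re-emitted at a different point.

\begin{definition}\label{def:wall}
A \emph{wall law} is a Borel family of probability measures $R(\tilde x,u;\cdot)$ on $\gamma_-$, indexed by $(\tilde x,u)\in\gamma_+$, such that $F=\mu_0$ satisfies
\begin{equation}\label{BC}
F\,d\gamma\big|_{\gamma_-}=\int_{\gamma_+}R(\tilde x,u;\cdot)\,F(\tilde x,u)\,d\gamma(\tilde x,u).
\end{equation}
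\end{definition}

The measure $\pi=R(\tilde x,u;dx\,dv)\,\mu_0(u)\,d\gamma(\tilde x,u)$ on $\gamma_+\times\gamma_-$ has the marginals $\mu_0\,d\gamma|_{\gamma_\pm}$. We disintegrate it as $\pi=\sigma(x,v;d\tilde x\,du)\,\mu_0(v)\,d\gamma(x,v)$, with $\sigma$ a probability kernel. If $F=\mu_0(1+h)$ and $h_\pm$ are the traces of $h$ on $\gamma_\pm$, then \eqref{BC} becomes
\begin{equation}\label{BCh}
h_-=Ph_+,\qquad Ph_+(x,v):=\int_{\gamma_+}h_+(\tilde x,u)\,\sigma(x,v;d\tilde x\,du).
\end{equation}

\begin{remark}
The following are wall laws: diffuse, specular and bounce-back reflection; the Maxwell and Cercignani--Lampis (C-L) conditions with measurable coefficients; velocity-dependent accommodation \cite{Ep}; and any deterministic map that preserves the Maxwellian flux. So is any convex combination of these with weights depending measurably on the point of the wall.
\end{remark}

\subsection{Main result}

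The possible limits are determined by what the wall conserves. Let $\PP$ be the space of functions
\[
\varphi=\mathbf a(t,x)+\mathbf b(t,x)\cdot v+\mathbf c(t,x)|v|^2\qquad\text{with}\qquad D\varphi=0.
\]
This classical $13$-dimensional space is spanned by $1$, $|v|^2$, $(x-tv)\cdot v$, $|x-tv|^2$ and the components of $v$, $x\times v$ and $x-tv$. We fix a norm on it. On $\gamma_+\times\gamma_-$ write $\Delta\varphi=\varphi(t,\tilde x,u)-\varphi(t,x,v)$, and define
\[
\NN=\{\varphi\in\PP:\ \Delta\varphi=0\ \ \pi\text{-a.e., for all }t\}.
\]
If $\varphi\in\NN$, then $\iint\varphi^2\mu_0\,dv\,dx$ is constant in time by Green's formula. As $\varphi$ is a polynomial in $t$, it does not depend on $t$. Hence $\mathbf a,\mathbf c$ are constants and $\mathbf b$ is a rigid velocity field. For small $\varphi\in\NN$, the Maxwellian $\mu_0e^{\varphi}$ is a steady solution of \eqref{BE}, \eqref{BC}.

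With $\varpi=|n(\tilde x)\cdot u|\,|n(x)\cdot v|\,e^{-|u|^2-|v|^2}$, we define the \emph{accommodation constant}
\begin{equation}\label{alpha}
\alpha=\inf\Big\{\int_0^1t(1-t)\int|\Delta\varphi|^2\,\varpi\,d\pi\,dt:\ \varphi\in\PP,\ \operatorname{dist}(\varphi,\NN)=1\Big\}.
\end{equation}
The quadratic form in \eqref{alpha} is definite on the finite-dimensional space $\PP/\NN$. Therefore $0<\alpha\le C(\Omega)$ for \emph{every} wall law.

Finally we set
\begin{equation}\label{exponents}
m=\max\Big\{12,\frac{36}{3+\KK}\Big\},\qquad p_*=5m,\qquad \beta=\min\Big\{1,\frac2{2-\KK}\Big\}.
\end{equation}
For $0\le\KK\le1$ this gives $p_*=60$ and $\beta=1$. We write $L^q(\mu_0)=L^q(\Omega\times\R^3;\mu_0\,dv\,dx)$. A \emph{solution} on $[0,T]$ is a function $F\ge0$ with $F/\mu_0\in L^\infty(0,T;L^{p_*}(\mu_0))$ that satisfies \eqref{BE} in distributions, and the initial condition and \eqref{BC} in the sense of traces. We check in Section 2 that these traces are well defined and integrable.

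\begin{theorem}\label{thm:local}
Let $\bar p>p_*$ and $F_0=\mu_0(1+h_0)\ge0$ with $h_0\in L^{\bar p}(\mu_0)$. There is $T>0$, depending only on $\Omega$, $B$, $\bar p$ and $\|h_0\|_{L^{\bar p}(\mu_0)}$, such that for every wall law the problem \eqref{BE}, \eqref{BC} has a solution on $[0,T]$ with $F(0)=F_0$. On any time interval, two solutions with the same initial datum coincide.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:global}
Let $p_*\le q<\bar p$, and consider an arbitrary wall law. There are $c>0$, depending only on $\Omega,B,\bar p,q$, and $\e,C>0$, depending in addition only on $\alpha$, with the following property. If $F_0=\mu_0(1+h_0)\ge0$ and
\[
\|h_0\|_{L^{\bar p}(\mu_0)}\le\e,
\]
then \eqref{BE}, \eqref{BC} has a unique global solution with $F(0)=F_0$, and
\begin{equation}\label{decay}
\Big\|\frac{F(t)-F_\infty}{\mu_0}\Big\|_{L^q(\mu_0)}\le C\,e^{-c\alpha t^\beta}\,\|h_0\|_{L^{\bar p}(\mu_0)}\qquad(t\ge0).
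\end{equation}
Here $F_\infty=\mu_0e^{\varphi_\infty}$, where $\varphi_\infty\in\NN$ is determined by $\iint(F_0-F_\infty)\varphi\,dv\,dx=0$ for all $\varphi\in\NN$.
\end{theorem}

\begin{remark}
The global theory near equilibrium has been developed one boundary model at a time. Guiraud \cite{Gui} treated hard spheres in convex domains for a restricted class of kernels. Guo's $L^2$--$L^\infty$ method \cite{G10} covers diffuse and bounce-back reflection, and specular reflection in analytic strictly convex domains. The specular case was extended to smooth convex, cylindrical and toroidal domains in \cite{KL1,KL2,KKL}, and to rotating Maxwellians in \cite{KY}. For the Maxwell condition, Briant and Guo \cite{BG} allow a coefficient larger than $\sqrt{2/3}$, and Medina \cite{Med1,Med2} allows a coefficient bounded below in a regime close to the hydrodynamic limit. Chen and Duan \cite{CD} treat a mixed condition whose specular part consists of two parallel plates.

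The starting point of the present work is Chen's paper \cite{Chen} on the C-L boundary. It proves local well-posedness for general accommodation coefficients and global stability for coefficients close to $1$, and it points out that the global problem is open otherwise. Wider ranges of coefficients were reached for free transport and for linear equations by Bernou \cite{Be1,Be2}. For large data there are renormalized solutions \cite{Ham,Mis}, without uniqueness or a rate. We know of no earlier global well-posedness result that uses only the axioms of a scattering kernel.
\end{remark}

\begin{remark}
The data may be unbounded and may contain vacuum. By interpolation, Theorem \ref{thm:global} applies to data of any given size in $L^{p}(\mu_0)$, $p>\bar p$, once $\|F_0-\mu_0\|_{L^1}$ is small enough; compare \cite{DW} for diffuse walls.

The wall is isothermal in all our results, so we do not address the steady problems of \cite{EGKM,Chen}. Our data must decay roughly like $\mu_0^{1-1/\bar p}$, and we obtain no pointwise bound. Thus Theorem \ref{thm:global} does not contain the $L^\infty$ theorems quoted above for their particular walls. We have not optimized $p_*$.
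\end{remark}

\subsection{The Cercignani--Lampis boundary and the failure of $L^\infty$ bounds}

Split velocities at the wall into tangential and normal parts. Let $\mathfrak g_1,\mathfrak g_2$ be independent standard Gaussian vectors in the plane. The C-L law re-emits $u$ at the same point, with velocity given by
\begin{equation}\label{CLlaw}
v_\parallel=(1-r_\parallel)u_\parallel+\sqrt{r_\parallel(2-r_\parallel)}\,\mathfrak g_1,\qquad
|v_\perp|=\big|\sqrt{1-r_\perp}\,(u_\perp,0)+\sqrt{r_\perp}\,\mathfrak g_2\big|.
\end{equation}
For $0<r_\perp\le1$ and $0<r_\parallel<2$ this is the kernel of \cite{CL,Chen}; see \cite{Lord}. Formula \eqref{CLlaw} also covers the singular cases, including specular and bounce-back reflection.

\begin{corollary}\label{cor:CL}
Theorems \ref{thm:local} and \ref{thm:global} hold for the C-L law with arbitrary Borel coefficients $r_\perp:\partial\Omega\to[0,1]$ and $r_\parallel:\partial\Omega\to[0,2]$. If $0<r_\parallel<2$ on a set of positive area, then $F_\infty$ is the multiple of $\mu_0$ that has the same mass as $F_0$.
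\end{corollary}

For the Maxwell condition with constant coefficient $\iota\in(0,1]$ we have $\pi\ge\iota\pi_{\rm diffuse}$. Hence $\alpha\ge c\iota$, and the rate in \eqref{decay} is at least proportional to $\iota$.

The next statement shows that an $L^\infty$ theory is impossible for general walls.

\begin{proposition}\label{prop:unbounded}
In the unit ball there is a local, deterministic wall law obeying reciprocity with the following property. For every $\epsilon\in(0,\frac12)$ and $T>0$, no function $F\ge0$ with $(1+|v|)^5F\in L^\infty([0,T]\times\Omega\times\R^3)$ satisfies \eqref{BE}, \eqref{BC} and $F(0)=\mu_0e^{\epsilon|v|^2}$.
\end{proposition}

For small $\epsilon$ these data satisfy the assumptions of Theorem \ref{thm:global}. The resulting global solution therefore leaves the usual weighted $L^\infty$ spaces at once.

\subsection{Difficulty and proof strategy}

The $L^2$--$L^\infty$ method follows a trajectory through many reflections and then changes variables. This uses the specific form of the wall. For a general wall, all we have is that $P$ is an average, so that by Jensen's inequality it decreases $\int\Phi(h)\mu_0\,d\gamma$ for every convex $\Phi$. We therefore work with $\int|h|^p\mu_0$. Three difficulties arise.

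\emph{The quadratic term.} The collision operator does not map $L^p$ into $L^p$. The missing integrability comes from dispersion, which we use along \emph{one free flight at a time}. An average of a function of $(t,x)$ along a flight is twice as integrable as the function. We prove this by the two-point change of variables familiar from the X-ray transform \cite{Dr}. In the whole space, related Strichartz estimates were used in \cite{CP,Ar,HJKL}. Here the obstacle is that a molecule may make arbitrarily many short flights. But flights of duration $\tau$ stay within distance of order $\tau^2$ from the wall, where velocity averages obey a weighted estimate. The two effects leave a positive power of $\tau$, and we can sum over all scales (Lemma \ref{lem:disp}). No boundary condition is used in this estimate.

\emph{The lack of damping.} Since $h$ is not small pointwise, the collision frequency may vanish on small sets. We also cannot insert a weight such as the factor $e^{-t|v|^2}$ of \cite{Chen}, because a general wall does not respect it. Instead we let the exponent $p(t)$ decrease. Differentiating an exponent, as in Gross's proof of hypercontractivity \cite{Gross}, produces the term $\frac{p'}pz\log z$ with $z=|h|^p$. This term controls $|v|^2z$. Moreover, once $\|h\|_{L^2}$ is exponentially small, $z$ lives where $\log z$ is of order $t$. The term then damps at the rate $t|p'(t)|$. This is enough for all time, although $p$ decreases only by a small total amount.

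\emph{The $L^2$ decay.} The test function method \cite{EGKM,BCMT} solves elliptic problems whose boundary conditions are adapted to the wall. We first show, without any boundary condition, that $h$ is close to $\PP$. This is a space-time Korn inequality, which we derive from Ne\v cas' inequality. The argument is a quantitative form of Guo's compactness proof \cite{G10}, and is related to \cite{AAMN,CDH}. The wall then matters only on the finite-dimensional space $\PP$.

\subsection{Outline}
Section 2 contains the dispersive estimate and the proof of Theorem \ref{thm:local}. Section 3 proves Theorem \ref{thm:global}, Corollary \ref{cor:CL} and Proposition \ref{prop:unbounded}. The estimates that involve only the velocity variable are collected in the appendix.

\section{Local well-posedness}

Write $\jv=(1+|v|^2)^{1/2}$. It is convenient to perturb around any equilibrium
\begin{equation}\label{mu}
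\mu=\mu_0e^{\varphi_\infty},\qquad\varphi_\infty\in\NN,\qquad|\varphi_\infty|\le\jv^2/100 .
\end{equation}
For Theorem \ref{thm:local} we take $\varphi_\infty=0$. For each $x$, $\mu(x,\cdot)$ is a Maxwellian with parameters in a fixed compact set, and $D\mu=0$. Since $\Delta\varphi_\infty=0$, the measure $\pi_\mu=e^{\varphi_\infty}\pi$ has the marginals $\mu\,d\gamma|_{\gamma_\pm}$ and the same kernel $\sigma$. So for $F=\mu(1+h)$ the boundary condition is still \eqref{BCh}, and
\begin{equation}\label{invariance}
\int_{\gamma_-}(Pf)\,\mu\,d\gamma=\int_{\gamma_+}f\,\mu\,d\gamma.
\end{equation}
We write $d\mu=\mu\,dv\,dx$, $L^q=L^q(d\mu)$ with norm $\|\cdot\|_q$, and $\iint_If\,d\mu=\int_I\int f\,d\mu\,dt$. In this section $I=[t_0,t_1]$ has length at most $1$. Unless stated otherwise, constants depend only on $\Omega$, $B$ and $\bar p$.

With the usual notation $f_*,f',f'_*$, set
\[
\Gamma_+(f,g)=\iint B\mu_*f_*'g'\,d\omega\,dv_*,\qquad\Gamma_-(f,g)=g\iint B\mu_*f_*\,d\omega\,dv_*,
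\]
\[
\Gamma=\Gamma_+-\Gamma_-,\qquad\nu=\Gamma_-(1,1)\sim\jv^{\KK},\qquad Kf=\Gamma_+(f,1)+\Gamma_+(1,f)-\Gamma_-(f,1),\qquad L=\nu-K.
\]
Put $\nu(F)=\Gamma_-(1+h,1)$, which is nonnegative when $F$ is. Equation \eqref{BE} takes the two equivalent forms
\begin{equation}\label{eqh}
Dh+Lh=\Gamma(h,h),\qquad Dh+\nu(F)h=Kh+\Gamma_+(h,h).
\end{equation}
We solve it by the positivity-preserving iteration $h^0=0$, $F^k=\mu(1+h^k)$,
\begin{equation}\label{iteration}
Dh^{k+1}+\nu(F^k)h^{k+1}=Kh^k+\Gamma_+(h^k,h^k),\qquad h^{k+1}_-=Ph^{k+1}_+,\qquad h^{k+1}(t_0)=h_0.
\end{equation}
For $z\ge0$ on $I\times\Omega\times\R^3$ we define
\[
[z]=\sup_{t\in I}\int z(t)\,d\mu+\iint_I\big(\jv^2z+|Dz|\big)\,d\mu.
\]
The main step of this section is the following.

\begin{proposition}\label{prop:local}
Let $0<\kappa\le1$, and let $p\in C^1(I)$ satisfy $p_*\le p\le\bar p$ and $\kappa\le-p'\le1$. Let $\mu(1+h_0)\ge0$ and $\|h_0\|_{p(t_0)}\le y_0$, where $y_0>0$. There are $c_*>0$ and $T_*=T_*(y_0,\kappa)>0$ such that, if
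\[
y_0\le c_*\kappa^2\qquad\text{or}\qquad|I|\le T_*,
\]
then \eqref{eqh}, \eqref{BCh} has a solution on $I$ with $h(t_0)=h_0$ and $F\ge0$. Moreover $z=|h/y_0|^{p(t)}$ satisfies
\[
\sup_{t\in I}\int z(t)\,d\mu+\kappa[z]\lesssim1.
\]
\end{proposition}

We first recall the elementary trace theory for $D$; see \cite{Uk,CIP}. A \emph{flight} is a maximal segment $t\mapsto(t,x_0+tv,v)$ in $I\times\Omega\times\R^3$. Let $W^q$ be the space of $f\in L^\infty(I;L^q)$ with $Df\in L^q(I;L^q)$. Such an $f$ is absolutely continuous on the closure of almost every flight. This defines $f(t)\in L^q$ for every $t$, as well as the traces $f_\pm$, and the chain rule holds. If $f\in W^1$ has integrable traces, we have Green's formula
\begin{equation}\label{Green}
\int f(t)\,d\mu+\int_{t_0}^t\Big(\int_{\gamma_+}-\int_{\gamma_-}\Big)f\mu\,d\gamma\,ds=\int f(t_0)\,d\mu+\iint_{[t_0,t]}Df\,d\mu.
\end{equation}

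Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. Fix $\xi\in C^{1,1}(\overline\Omega)$, positive in $\Omega$ and equal to $d$ near $\partial\Omega$. For $0\le z\in W^1$, apply \eqref{Green} to $\min(z,N)(v\cdot\nabla\xi)\jv^{-2}$. The two boundary terms have the same sign, and letting $N\to\infty$ gives
\begin{equation}\label{trace}
\int_I\int_{\gamma_\pm}z\,\frac{|n\cdot v|}{\jv^2}\,\mu\,d\gamma\,dt\lesssim\|z\|_{W^1}.
\end{equation}
By the Cauchy--Schwarz inequality, $\sqrt z$ has integrable traces. Taking $z=f^4$, we see that the trace maps are bounded from $W^4$ to $L^2(\mu\,d\gamma\,dt)$. By Lemma \ref{lem:basic}, a solution has $Dh\in L^\infty(I;L^8)$. It therefore belongs to $W^4$, and \eqref{BCh} is meaningful.

\begin{lemma}\label{lem:linear}
Let $a,S\in L^8(I;L^8)$ with $a\ge0$, and let $g_0\in L^8$. There is a unique $g\in W^4$ with
\[
Dg+ag=S,\qquad g_-=Pg_+,\qquad g(t_0)=g_0.
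\]
It is nonnegative if $g_0$ and $S$ are, and bounded if $g_0$ and $S$ are. The map $(g_0,S)\mapsto g$ is continuous into $W^4\cap L^\infty(I;L^8)$.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{Green} for $g^2$, Jensen's inequality and \eqref{invariance}.

Suppose the data are bounded and nonnegative. Put $g^{(0)}=0$, and define $g^{(i+1)}$ by integrating the equation along flights with the inflow $Pg^{(i)}_+$. The sequence increases and is bounded by $\|g_0\|_\infty+(t-t_0)\|S\|_\infty$. Its limit is a solution. By linearity this covers all bounded data.

Formula \eqref{Green} for $g^8$ then gives $\|g(t)\|_8\le\|g_0\|_8+\int_I\|S\|_8$. This also bounds $Dg=S-ag$ in $L^4(I;L^4)$. The general case follows by density.
\end{proof}

Given $\kappa\in(0,1]$ and $M\ge0$, we write
\[
\dbl z=\sup_{t\in I}\int z(t)\,d\mu+\kappa[z]+M\iint_Iz\,d\mu.
\]
The next lemma contains the gain produced by a decreasing exponent.

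\begin{lemma}\label{lem:energy}
Let $p\in C^1(I)$ with $2\le p\le\bar p$ and $\kappa\le-p'\le1$. Let $g\in W^4$ satisfy \eqref{BCh}, and suppose that $z=|g|^{p(t)}$ has $[z]<\infty$. Then
\begin{equation}\label{Greenineq}
\int z(t)\,d\mu\le\int z(t_0)\,d\mu+\iint_{[t_0,t]}Dz\,d\mu.
\end{equation}
If $Dg+(a+M)g=S$ with $a\ge0$, then for a constant $C_0=C_0(\Omega,\bar p)\ge1$,
\begin{equation}\label{energy}
\dbl z\le C_0\Big(1+\int z(t_0)\,d\mu+\iint_I|S|\,z^{1-1/p}\,d\mu\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $z_N=z$ where $z\le N^2$, and $z_N=2N\sqrt z-N^2$ elsewhere. For fixed $t$ this is a convex function of $g$, and its traces are integrable by \eqref{trace}. By Jensen's inequality and \eqref{invariance}, the boundary term in \eqref{Green} for $z_N$ is nonnegative. Since $Dz_N=\min(1,N/\sqrt z)Dz$, letting $N\to\infty$ gives \eqref{Greenineq}.

By the chain rule,
\begin{equation}\label{Dz}
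Dz=\frac{p'}p\,z\log z-p(a+M)z+p\,z^{1-1/p}\operatorname{sgn}(g)\,S.
\end{equation}
Young's inequality gives $z\log z\ge\frac18\jv^2z-e^{\jv^2/8}$. Therefore
\[
Dz\le-\frac{\kappa}{8\bar p}\jv^2z-Mz+S_1,\qquad S_1:=e^{\jv^2/8}+\bar p\,|S|\,z^{1-1/p}.
\]
Note that $e^{\jv^2/8}\in L^1$. Inserting this in \eqref{Greenineq} bounds every term of $\dbl z$ except the one with $|Dz|$. For that term use $|Dz|\le2S_1-Dz$, together with $-\iint_IDz\,d\mu\le\int z(t_0)\,d\mu$, which is again \eqref{Greenineq}.
\end{proof}

The next two lemmas use no boundary condition. Fix a measurable unit vector field $e(x)$ equal to $\nabla d$ near $\partial\Omega$, and put
\[
\rho_w(t,x)=\int_{\R^3}w\,\frac{(v\cdot e(x))^2}{\jv^2}\,\mu\,dv.
\]
Multipliers like the one below were used for kinetic diffusion equations in \cite{CM}.

\begin{lemma}\label{lem:layer}
For $w\ge0$ we have $\int_I\int_\Omega\rho_w\,d^{-7/8}\,dx\,dt\lesssim[w]$.
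\end{lemma}

\begin{proof}
For $0<\epsilon<1$, the function $\chi=\big((\xi+\epsilon)^{1/8}-\epsilon^{1/8}\big)(v\cdot\nabla\xi)\jv^{-2}$ is uniformly bounded and vanishes on $\partial\Omega$. It satisfies
\[
D\chi\ge\tfrac18(\xi+\epsilon)^{-7/8}(v\cdot\nabla\xi)^2\jv^{-2}-C.
\]
Apply \eqref{Green} to $w\chi$ and let $\epsilon\to0$. This gives the estimate near $\partial\Omega$. Away from $\partial\Omega$ it is trivial.
\end{proof}

We come to the dispersive estimate.

\begin{lemma}\label{lem:disp}
For $\rho=\rho(t,x)\ge0$ and $z\ge0$,
\begin{equation}\label{disp}
\int_I\int_\Omega\int_{\R^3}\jv\,\rho^{2/m}(z\mu)^{1-1/m}\,dv\,dx\,dt\lesssim\Big(\int_I\int_\Omega\rho\,d^{-7/8}\,dx\,dt\Big)^{2/m}[z]^{1-1/m}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Decomposition by flight time.}
Let $\ell(x,v)$ be the length of the component of $\{s\in\R:x+sv\in\Omega\}$ that contains $0$. Let $r_0$ be a radius for the uniform interior ball condition. If $d(x)<r_0$, then $x$ lies at distance $r_0-d(x)$ from the center of a ball of radius $r_0$ contained in $\Omega$. Every chord of that ball through $x$ has length at least $2\sqrt{r_0d(x)}$. If $d(x)\ge r_0$, the ball $B(x,d(x))$ gives the same bound. Hence
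\begin{equation}\label{flight}
\min\{\ell(x,v),\jv^{-2}\}\gtrsim d(x)^{1/2}\jv^{-2}.
\end{equation}
For $\tau\in\{2^{-1},2^{-2},\dots\}$ let $U_\tau$ be the set of $(x,v)\in\Omega\times\R^3$ where the left side of \eqref{flight} lies in $(\tau,2\tau]$. On $U_\tau$,
\begin{equation}\label{Utau}
\ell>\tau,\qquad\tau\jv^2\le1,\qquad1\lesssim(\tau\jv^2)^{7/4}\,d^{-7/8}.
\end{equation}

Fix $\tau$, and cut $I$ into intervals $J$ of length $\tau$, the last one possibly shorter. Let $J^*=\{t\in I:\operatorname{dist}(t,J)\le\tau\}$. These sets have bounded overlap. Put $Z=z\mu$, and extend $\rho$, $Z$ and $DZ=\mu Dz$ by zero for $x\notin\Omega$. For a line $(x_0,v)\in\R^6$ define
\[
E=\{t\in J:(x_0+tv,v)\in U_\tau\},\qquad X=\int_E\rho^{2/m}(t,x_0+tv)\,dt,\qquad Z^\sharp=\sup_{t\in E}Z(t,x_0+tv,v),
\]
with $Z^\sharp=0$ if $E$ is empty. The contribution of $J\times U_\tau$ to the left side of \eqref{disp} is at most
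\[
\mathcal I_{\tau,J}=\iint_{\R^6}\jv\,X\,(Z^\sharp)^{1-1/m}\,dx_0\,dv.
\]

\textbf{Step 2. Estimate of $Z^\sharp$.}
Let $t\in E$. Since $\ell>\tau$, the time $t$ belongs to a subinterval of $J^*$ during which the line stays in $\Omega$, and which either has length at least $\tau$ or contains an endpoint of $I$. Integrating along the line, we get
\[
Z^\sharp\le\frac1\tau\int_{J^*}Z\,dt+\int_{J^*}|DZ|\,dt+\sum_{t\in\partial I\cap J^*}Z(t).
\]
We integrate in $(x_0,v)$, and use that $\tau\jv^2\le1$ when $E$ is not empty. This gives
\begin{equation}\label{sharp}
\iint Z^\sharp\,dx_0\,dv\lesssim[z],\qquad\sum_Jb_J\lesssim[z],\qquad\text{where }b_J:=\tau\iint\jv^2Z^\sharp\,dx_0\,dv.
\end{equation}

\textbf{Step 3. Estimate of $X$.}
Write $\rho_i=\rho(s_i,x_0+s_iv)$ for $i=1,2$. Then
\[
X^2=\iint_{E\times E}\big(\rho_1\rho_2|s_1-s_2|^3\big)^{2/m}|s_1-s_2|^{-6/m}\,ds_1\,ds_2.
\]
As $6/(m-2)<1$, H\"older's inequality gives
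\[
X^m\lesssim\tau^{m-5}\iint_{E\times E}\rho_1\rho_2|s_1-s_2|^3\,ds_1\,ds_2.
\]
We insert the last inequality of \eqref{Utau} at both points. The map $(x_0,v)\mapsto(x_0+s_1v,x_0+s_2v)$ has Jacobian $|s_1-s_2|^3$. Therefore
\begin{equation}\label{Xray}
\iint\jv^{-7}X^m\,dx_0\,dv\lesssim\tau^{m-3/2}\varrho_J^2,\qquad\varrho_J:=\int_J\int_\Omega\rho\,d^{-7/8}\,dx\,dt.
\end{equation}

\textbf{Step 4. Summation.}
Since $m\ge11$,
\[
\jv X(Z^\sharp)^{1-1/m}\le\big(\jv^{-7}X^m\big)^{1/m}\big(\jv^2Z^\sharp\big)^{1-2/m}(Z^\sharp)^{1/m}.
\]
By H\"older's inequality, \eqref{sharp} and \eqref{Xray},
\[
\mathcal I_{\tau,J}\lesssim\tau^{1-\frac3{2m}}\varrho_J^{2/m}\,(b_J/\tau)^{1-2/m}\,[z]^{1/m}=\tau^{\frac1{2m}}\varrho_J^{2/m}\,b_J^{1-2/m}\,[z]^{1/m}.
\]
We sum over $J$ by H\"older's inequality, and then over the dyadic values of $\tau$.
\end{proof}

We now apply this to the collision terms. The symbol $\flat$ stands for any one of $v_*,v',v_*'$, and
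\[
d\Sigma=B\mu\mu_*\,d\omega\,dv_*\,dv\,dx\,dt.
\]
Lemma \ref{lem:velocity} in the appendix gives $\iint B\mu_*^{1/2}(w\mu)(\flat)^{2/m}\,d\omega\,dv_*\lesssim\jv\rho_w^{2/m}$. Combining it with Lemmas \ref{lem:layer} and \ref{lem:disp}, we obtain the key estimate
\begin{equation}\label{key}
\int B\mu_*^{1/2}\,(w\mu)(\flat)^{2/m}\,(z\mu)^{1-1/m}\,d\omega\,dv_*\,dv\,dx\,dt\lesssim[w]^{2/m}[z]^{1-1/m}.
\end{equation}
Because $\mu\mu_*\lesssim\mu^{1-1/m}\mu_*^{1/2+2/m}$, the case $\flat=v_*$ implies
\begin{equation}\label{keyloss}
\int w_*^{2/m}z^{1-1/m}\,d\Sigma\lesssim[w]^{2/m}[z]^{1-1/m}.
\end{equation}
The single exponent $m$ controls all larger exponents, including those that vary in time.

\begin{lemma}\label{lem:trilinear}
Let $p:I\to[m+1,\bar p]$ be measurable, let $\eta>0$, and let $z\ge0$. Then
\begin{align}
\iint_I|\Gamma_+(f,g)|\,z^{1-1/p}d\mu&\le\eta\big([|f|^p]\,[|g|^p]+[z]\big)+C_\eta\iint_Iz\,d\mu,\label{gain}\\
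\iint_I|\Gamma_-(f,g)|\,z^{1-1/p}d\mu&\le\eta\Big([|f|^p]^2+\iint_I\nu|g|^{2p}d\mu+[z]\Big)+C_\eta\iint_Iz\,d\mu.\label{loss}
\end{align}
\end{lemma}

\begin{proof}
For $A\ge0$ and $0<\epsilon\le1$ we have $A^{1/p}\le\epsilon A^{1/m}+\epsilon^{-m}$. By homogeneity,
\begin{equation}\label{reduce}
A^{1/p}z^{1-1/p}\le\epsilon A^{1/m}z^{1-1/m}+\epsilon^{-m}z.
\end{equation}
The last term contributes $\epsilon^{-m}\iint_I\nu z\,d\mu$. Since $\nu\lesssim\jv$, this is at most $\frac\eta2[z]+C_{\epsilon,\eta}\iint_Iz\,d\mu$.

Put $w=|f|^p$ and $\tilde w=|g|^p$. For the gain term, $A=w_*'\tilde w'$. From $\mu\mu_*=\mu'\mu_*'$ we get
\[
\mu\mu_*A^{1/m}z^{1-1/m}=\mu_*^{1-1/m}\,(w\mu)(v_*')^{1/m}\,(\tilde w\mu)(v')^{1/m}\,(z\mu)^{1-1/m}.
\]
By the Cauchy--Schwarz inequality and \eqref{key},
\[
\int A^{1/m}z^{1-1/m}d\Sigma\lesssim([w][\tilde w])^{1/m}[z]^{1-1/m}\le[w][\tilde w]+[z].
\]
For the loss term, $A=w_*\tilde w$. We use $A^{1/m}z^{1-1/m}\le w_*^{2/m}z^{1-1/m}+\tilde w^2+z$ and \eqref{keyloss}. In both cases we finish by taking $\epsilon$ to be a small multiple of $\eta$.
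\end{proof}

For the linear term, Lemma \ref{lem:tail} with $N=0$ gives
\begin{equation}\label{Kbound}
\iint_I|Kf|\,z^{1-1/p}\,d\mu\lesssim\iint_I(|f|^p+z)\,d\mu.
\end{equation}

Differences of solutions are estimated with a lower exponent. Let $\mathcal X$ be the space of functions with $\sup_I(\|f\|_{p_*}+\|Df\|_4)<\infty$, and put $C_1=8C_0$.

\begin{lemma}\label{lem:diff}
Let $h_1,h_2\in\mathcal X$ have norms at most $H$, and take $p(t)=m+2-(t-t_0)$ and $\kappa=1$. There is $M=M(H)$ with the following property. Suppose that $f,g\in\mathcal X$, that $g$ satisfies \eqref{BCh} and $g(t_0)=0$, and that for some $a\ge0$,
\begin{equation}\label{diffeq}
Dg+ag=Kf+\Gamma_+(f,h_1)+\Gamma_+(h_2,f)-\Gamma_-(f,h_1).
\end{equation}
Define $\mathsf B=\{f\in\mathcal X:\dbl{\,|e^{-M(t-t_0)}f|^p\,}\le C_1\}$. If $f\in\mathsf B$, then $2g\in\mathsf B$. Moreover, every element of $\mathcal X$ has a positive multiple in $\mathsf B$.
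\end{lemma}

\begin{proof}
We have $|D|f|^p|\lesssim|f|^p|\log|f||+|f|^{p-1}|Df|$ and $2p<p_*$. So $[|f|^p]$ and $\iint_I\nu|f|^{2p}d\mu$ are bounded in terms of $\|f\|_{\mathcal X}$, and $[|\epsilon f|^p]\to0$ as $\epsilon\to0$. This proves the last assertion.

Let $w=|e^{-M(t-t_0)}f|^p$ and $z=|2e^{-M(t-t_0)}g|^p$. By \eqref{energy}, \eqref{Kbound} and Lemma \ref{lem:trilinear},
\[
\dbl z\le C_0\Big(1+C\iint_I(w+z)\,d\mu+\eta C_H\big(1+[w]^2+[z]\big)+C_\eta\iint_Iz\,d\mu\Big).
\]
Here $[w]\le C_1$ and $\iint_Iw\,d\mu\le C_1/M$. Choosing first $\eta$ small and then $M$ large, we get $\dbl z\le3C_0+\frac12\dbl z$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:local}}]
\textbf{Step 1. Uniform bounds.}
Let $y=y_0e^{M(t-t_0)}$, $\bar y=\max_Iy$, $f^k=h^k/y$ and $z_k=|f^k|^{p(t)}$. We show by induction that $F^k\ge0$ and $\dbl{z_k}\le C_1$. This holds for $k=0$. Assume it for $k$.

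By Lemmas \ref{lem:basic} and \ref{lem:linear}, $h^{k+1}$ is well defined. The function $1+h^{k+1}$ solves the same linear problem with the source $\Gamma_+(1+h^k,1+h^k)\ge0$ and the datum $1+h_0\ge0$. Hence $F^{k+1}\ge0$. Next,
\[
Df^{k+1}+(\nu(F^k)+M)f^{k+1}=Kf^k+y\,\Gamma_+(f^k,f^k).
\]
Let $g$ solve this problem with the source and the initial datum truncated at height $N$. Then $g$ is bounded, so $z=|g|^p$ has $[z]<\infty$. By \eqref{energy}, \eqref{gain} and \eqref{Kbound},
\[
\dbl z\le C_0\Big(2+C\iint_I(z_k+z)\,d\mu+\bar y\eta\big([z_k]^2+[z]\big)+\bar yC_\eta\iint_Iz\,d\mu\Big).
\]
Recall that $[z_k]\le C_1/\kappa$ and $\iint_Iz_k\,d\mu\le C_1/M$. Thus there are constants $c_1,C_2>0$ such that
\begin{equation}\label{choice}
\bar y\eta\le c_1\kappa^2,\qquad M\ge C_2(1+\bar yC_\eta)
\end{equation}
imply $\dbl z\le4C_0+\frac12\dbl z$, that is, $\dbl z\le C_1$. As $N\to\infty$, $g\to f^{k+1}$ in $W^4$. Fatou's lemma, along a subsequence on which $g$ and $Dg$ converge almost everywhere, gives $\dbl{z_{k+1}}\le C_1$.

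It remains to arrange \eqref{choice}. In the first case of the proposition we take $\eta=1$, $M=2C_2$ and $c_*$ small. In the second case we take $\eta=c_1\kappa^2/(3y_0)$, $M=C_2(1+3y_0C_\eta)$ and $T_*=\min(1,1/M)$, so that $\bar y\le3y_0$. In both cases $M|I|\lesssim1$. Hence replacing $y$ by $y_0$ in $z_k$ changes $\sup_I\int z_k\,d\mu$ and $\dbl{z_k}$ by at most a constant factor.

\textbf{Step 2. Convergence.}
By Step 1 and Lemma \ref{lem:basic}, the sequence $h^k$ is bounded in $\mathcal X$. For $k\ge1$, equation \eqref{diffeq} holds with
\[
g=h^{k+1}-h^k,\quad f=h^k-h^{k-1},\quad h_1=h^k,\quad h_2=h^{k-1},\quad a=\nu(F^k).
\]
By Lemma \ref{lem:diff} and linearity, there is $\epsilon>0$ with $2^k\epsilon(h^{k+1}-h^k)\in\mathsf B$ for all $k$. So $h^k$ converges in $L^\infty(I;L^{m+1})$. By \eqref{iteration} and Lemma \ref{lem:basic} it converges in $W^4$, and hence its traces converge. The limit is a solution with $F\ge0$, and the stated bound follows from Fatou's lemma.
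\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:local}}]
For existence, apply Proposition \ref{prop:local} with $\mu=\mu_0$, $\kappa=\min(1,\bar p-p_*)$ and $p(t)=\bar p-\kappa t$. No constant in this section depends on the wall.

For uniqueness, let $F_i=\mu_0(1+h_i)$, $i=1,2$, be two solutions on $I$ with the same initial datum. Then $h_i\in\mathcal X$, and $f=g=h_1-h_2$ satisfies \eqref{diffeq} with $a=\nu(F_2)$. By Lemma \ref{lem:diff}, there is $\epsilon>0$ with $2^k\epsilon g\in\mathsf B$ for all $k$. Hence $g=0$. Longer intervals are covered by repeating this argument.
\end{proof}

\section{Global stability}

We keep the equilibrium $\mu$ of \eqref{mu}. Orthogonality to $\NN$ refers to $L^2(d\mu)$. Theorem \ref{thm:global} will follow from the next proposition.

\begin{proposition}\label{prop:global}
Let $p_*\le p_1<p_2\le\bar p$. There are $c=c(\Omega,B)>0$ and $\e,C>0$, depending only on $\Omega,B,\bar p,p_1,p_2,\alpha$, with the following property. If $\mu(1+h_0)\ge0$, $h_0\perp\NN$ and $\|h_0\|_{p_2}\le\e$, then \eqref{eqh}, \eqref{BCh} has a global solution with $h(0)=h_0$ and $F\ge0$, and
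\[
\|h(t)\|_{p_1}\le C\|h_0\|_{p_2},\qquad\|h(t)\|_2\le Ce^{-c\alpha t^\beta}\|h_0\|_{p_2}.
\]
\end{proposition}

Let $\Pi$ be the orthogonal projection of $L^2(\mu(x,\cdot)dv)$ onto the span of $1,v,|v|^2$. Write $h^\perp=h-\Pi h$ and $\|f\|_\nu=\|\nu^{1/2}f\|_2$. We have $L\Pi=0$, $\Pi L=0$ and $\Pi\Gamma(h,h)=0$. We also use the classical coercivity estimate \cite{CIP,G03,Mou}
\begin{equation}\label{coercive}
\int hLh\,d\mu\gtrsim\|h^\perp\|_\nu^2 .
\end{equation}
It is uniform in $\mu$, by translation and scaling in $v$.

In the next three lemmas $I=[0,1]$. They hold on every unit interval after a translation in time. For a solution $h$ on $I$ we put
\[
\GG=\int_I\|\nu^{-1/2}\Gamma(h,h)\|_2^2\,dt,\qquad\EE^2=\int_I\|h^\perp\|_\nu^2\,dt+\GG.
\]
The first lemma does not use the boundary condition.

\begin{lemma}\label{lem:Korn}
There is $\varphi\in\PP$ such that $\int_I\|h-\varphi\|_\nu^2\,dt\lesssim\EE^2$.
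\end{lemma}

\begin{proof}
Let $O=(0,1)\times\Omega$ and $\Pi h=\mathbf a+\mathbf b\cdot v+\mathbf c|v|^2$. Then
\[
\partial_t\mathbf a+(\partial_t\mathbf b+\nabla\mathbf a)\cdot v+\sum_{i,j}(\delta_{ij}\partial_t\mathbf c+\partial_i\mathbf b_j)v_iv_j+\nabla\mathbf c\cdot v|v|^2=\Gamma(h,h)-Lh^\perp-Dh^\perp.
\]
The functions $1$, $v_i$, $v_iv_j$ $(i\le j)$ and $v_i|v|^2$ are linearly independent on the unit ball. We test the equation against a dual family in $C_c^\infty(\{|v|<1\})$. Using \eqref{Lbound}, we find that
\[
\mathcal A(\mathbf a,\mathbf b,\mathbf c):=\big(\partial_t\mathbf a,\ \ \partial_t\mathbf b+\nabla\mathbf a,\ \ 2\delta_{ij}\partial_t\mathbf c+\partial_i\mathbf b_j+\partial_j\mathbf b_i,\ \ \nabla\mathbf c\big)
\]
has $H^{-1}(O)$ norm at most $C\EE$.

We claim that every third-order derivative of $(\mathbf a,\mathbf b,\mathbf c)$ in $(t,x)$ is a linear combination of second-order derivatives of $\mathcal A$. Write $\equiv$ for equality modulo derivatives of $\mathcal A$ of the matching order. Then $\partial_t\mathbf a\equiv0$ and $\nabla\mathbf c\equiv0$. For $s_{ij}=\partial_i\mathbf b_j+\partial_j\mathbf b_i$ we get $\nabla s_{ij}\equiv0$, and hence
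\[
2\partial_i\partial_j\mathbf b_k=\partial_is_{jk}+\partial_js_{ik}-\partial_ks_{ij}\equiv0.
\]
Also $\partial_t^2\mathbf b\equiv-\nabla\partial_t\mathbf a\equiv0$. This covers all third derivatives of $\mathbf b$. The remaining ones are $\nabla^3\mathbf a\equiv-\partial_t\nabla^2\mathbf b\equiv0$ and $\partial_t^3\mathbf c\equiv-\partial_1\partial_t^2\mathbf b_1\equiv0$. The claim follows. So all third derivatives have $H^{-3}(O)$ norm at most $C\EE$.

Ne\v cas' inequality \cite{Ne,AG} states that on a bounded connected Lipschitz domain $O$, for each integer $k\ge0$ and $f\in H^{-k}(O)$,
\[
\inf_{C\in\R}\|f-C\|_{H^{-k}(O)}\lesssim\|\nabla_{t,x}f\|_{H^{-k-1}(O)}.
\]
We apply it with $k=2,1,0$ in turn. This gives a triple $V$ of polynomials of degree at most two with $\|(\mathbf a,\mathbf b,\mathbf c)-V\|_{L^2(O)}\lesssim\EE$. Then $\|\mathcal AV\|_{H^{-1}(O)}\lesssim\EE$. These triples form a finite-dimensional space, so $V$ lies within distance $C\EE$ of the kernel of $\mathcal A$. That kernel corresponds to $\PP$.
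\end{proof}

\begin{lemma}\label{lem:L2}
Let $h$ be a solution on $I$ with $h(0)\perp\NN$. Then $h(t)\perp\NN$ for all $t\in I$, and
\begin{gather}
\|h(t')\|_2^2\le\|h(t)\|_2^2+C\GG\qquad(t\le t'),\label{L2a}\\
\|h(1)\|_2^2+c\alpha\int_I\|h\|_\nu^2\,dt\le\|h(0)\|_2^2+C\GG.\label{L2b}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varphi\in\NN$. The boundary term in \eqref{Green} for $h\varphi$ is the time integral of
\[
\int\Delta(h\varphi)\,d\pi_\mu=\int\varphi(x,v)\,\Delta h\,d\pi_\mu,
\]
which vanishes by \eqref{BCh}. Hence $h(t)\perp\NN$.

For the same reason, the boundary term for $h^2$ is the time integral of $\int|\Delta h|^2d\pi_\mu$. Let $\mathcal D$ denote this integral over $I$. From \eqref{Green}, \eqref{coercive} and $\Pi\Gamma(h,h)=0$ we obtain \eqref{L2a} and
\begin{equation}\label{L2c}
\|h(1)\|_2^2+c(\mathcal D+\EE^2)\le\|h(0)\|_2^2+C\GG.
\end{equation}

Now take $\varphi\in\PP$ from Lemma \ref{lem:Korn} and put $r=h-\varphi$. Since $Dr=\Gamma(h,h)-Lh^\perp$, we have
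\[
\int_I\big(\|r\|_\nu^2+\|\nu^{-1/2}Dr\|_2^2\big)\,dt\lesssim\EE^2.
\]
The multiplier $\chi=t(1-t)(v\cdot\nabla\xi)\jv^{-5}$ is bounded, and $|D\chi|\lesssim\jv^{-3}\lesssim\nu$. So \eqref{Green} for $r^2\chi$ gives
\[
\int_It(1-t)\int_{\gamma_\pm}r^2\,|n\cdot v|\jv^{-5}\mu\,d\gamma\,dt\lesssim\EE^2.
\]
By \eqref{mu},
\[
\varpi\,d\pi\lesssim\min\big\{1,\ |n(\tilde x)\cdot u|\langle u\rangle^{-5},\ |n(x)\cdot v|\jv^{-5}\big\}\,d\pi_\mu.
\]
Since $\Delta\varphi=\Delta h-\Delta r$, the definition \eqref{alpha} yields $\alpha\operatorname{dist}(\varphi,\NN)^2\lesssim\mathcal D+\EE^2$. As $\alpha\lesssim1$, there is $\varphi_1\in\NN$ with
\[
\alpha\int_I\|h-\varphi_1\|_\nu^2\,dt\lesssim\mathcal D+\EE^2.
\]
Finally, $h\perp\NN$ gives $\|\varphi_1\|_2^2=\iint_I(\varphi_1-h)\varphi_1\,d\mu$. All norms on $\PP$ are equivalent, so $\|\varphi_1\|_\nu^2\lesssim\int_I\|h-\varphi_1\|_\nu^2\,dt$. Thus $\alpha\int_I\|h\|_\nu^2\,dt\lesssim\mathcal D+\EE^2$, and \eqref{L2b} follows from \eqref{L2c}.
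\end{proof}

Interpolation between $L^2$ and $L^{p_*}$ bounds $\GG$ only by a power of $\|h\|_2$ below two, which is not enough. Dispersion gives a power above two.

\begin{lemma}\label{lem:super}
Let $h$ be a solution on $I$ with $\sup_I\|h\|_{p_*}\le HY$, where $0<Y\le1$. Put $\delta=\sup_I\|h\|_2/Y$ and $\vartheta=\frac1{2m}$. Then $\GG\le C_HY^4\delta^{2+\vartheta}$.
\end{lemma}

\begin{proof}
Let $f=h/Y$, so that $Df=-Lf+Y\Gamma(f,f)$. Let $k\ge2$. By Young's inequality and the symmetries of $d\Sigma$,
\[
\iint_I|f|^{k-1}|Df|\,d\mu\lesssim\iint_I\nu\big(|f|^k+|f|^{k+1}\big)\,d\mu.
\]
Hence, by H\"older's inequality for the measure $f^2d\mu$,
\begin{equation}\label{fk}
[|f|^k]\lesssim\sup_I\int\jv^2f^2(1+|f|)^{k-1}\,d\mu\le C_H\,\delta^{2(1-\epsilon)},
\end{equation}
provided that $0<\epsilon<1$ and $2+(k-1)/\epsilon<p_*$. Since $p_*=5m$ and $m\ge12$, this condition holds for $(k,\epsilon)=(m,\frac14)$ and for $(k,\epsilon)=(\frac{2m}{m-1},\frac1{4m})$. By \eqref{Lbound}, \eqref{keyloss} and \eqref{fk},
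\[
Y^{-4}\GG\lesssim\int f_*^2f^2\,d\Sigma\lesssim\big[|f|^m\big]^{2/m}\big[|f|^{\frac{2m}{m-1}}\big]^{1-1/m}\le C_H\,\delta^{\frac3m+2(1-\frac1{4m})(1-\frac1m)}.
\]
The last exponent exceeds $2+\vartheta$, and $\delta\lesssim H$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:global}}]
We may assume $h_0\ne0$. We translate time so that the initial time is a large number $t_0\ge16$, and set
\[
p(t)=p_1+t^{-1/4},\qquad y(t)=Yt^{-4},\qquad f=h/y,\qquad z=|f|^{p(t)}.
\]
We require $p(t_0)\le p_2$. Let $\lambda$ be a fixed multiple of $\alpha$, chosen in Step 2. We prove by induction on $s\in t_0+\{0,1,2,\dots\}$ that the solution exists up to time $s$, with $h(s)\perp\NN$ and
\begin{equation}\label{induction}
\int z(s)\,d\mu\le1-s^{-1/4},\qquad\|h(s)\|_2\le Ye^{-\lambda s^\beta}.
\end{equation}

The constants $c,C$ below do not depend on $t_0$, $s$, $Y$ or $\alpha$. We shall need $Y\le Y_0$ for a small constant $Y_0\le1$, and $t_0$ large depending on $\alpha$. Once $t_0$ is fixed we set $Y=A\|h_0\|_{p_2}$, with $A$ so large that \eqref{induction} holds at $s=t_0$. We then take $\e=Y_0/A$. Assume \eqref{induction} at time $s$, and let $I=[s,s+1]$.

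\textbf{Step 1. Continuation.}
On $I$ we may take $\kappa=\frac14(s+1)^{-5/4}$. We have $\|h(s)\|_{p(s)}\le y(s)$, and $y(s)\le c_*\kappa^2$ if $Y_0$ is small. So Proposition \ref{prop:local} continues the solution to $I$. The factor $(y(s)/y(t))^{p(t)}$ is bounded in $C^1(I)$. Therefore
\begin{equation}\label{rough}
\sup_I\int z\,d\mu\lesssim1,\qquad[z]\lesssim s^{5/4}.
\end{equation}
In particular $\sup_I\|h\|_{p_1}\lesssim Y$.

\textbf{Step 2. The $L^2$ norm.}
Let $\delta=\sup_I\|h\|_2/Y\lesssim1$. By \eqref{L2a} and Lemma \ref{lem:super}, $\delta^2\le e^{-2\lambda s^\beta}+CY^2\delta^2$. If $Y_0$ is small, this gives
\begin{equation}\label{delta}
\delta\le2e^{-\lambda s^\beta},\qquad\GG\lesssim Y^2e^{-(2+\vartheta)\lambda s^\beta}.
\end{equation}
For $|v|^2\le s^\beta$ we have $\nu\gtrsim s^{\beta-1}$, by the definition of $\beta$. The complementary set has $\mu$-measure at most $Ce^{-s^\beta/4}$. Hence
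\[
\|h\|_2^2\lesssim s^{1-\beta}\|h\|_\nu^2+e^{-s^\beta/8}\|h\|_4^2.
\]
Together with \eqref{L2a}, this gives
\[
\|h(s+1)\|_2^2\lesssim s^{1-\beta}\int_I\|h\|_\nu^2\,dt+Y^2e^{-s^\beta/8}+\GG.
\]
We multiply by $8\lambda s^{\beta-1}$ and add the result to \eqref{L2b}. Choose $\lambda\le\frac1{32}$ to be a sufficiently small multiple of $\alpha$. Then, by \eqref{delta},
\[
(1+8\lambda s^{\beta-1})\|h(s+1)\|_2^2\le Y^2e^{-2\lambda s^\beta}\big(1+Ce^{-\vartheta\lambda s^\beta}\big).
\]
Here $1+8\lambda s^{\beta-1}\ge e^{4\lambda s^{\beta-1}}$, and $Ce^{-\vartheta\lambda s^\beta}\le2\lambda s^{\beta-1}$ for large $t_0$. Since $(s+1)^\beta\le s^\beta+s^{\beta-1}$, the second inequality in \eqref{induction} holds at time $s+1$.

\textbf{Step 3. The linear term in the high norm.}
Put $\Lambda=\lambda s^\beta/2$. For large $t_0$, \eqref{delta} gives
\begin{equation}\label{small}
\sup_I\|f\|_2\le e^{-\Lambda}.
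\end{equation}
We claim that, with $c_3=2/(m\bar p(\bar p+1))$,
\begin{equation}\label{Kfine}
\iint_I|Kf|\,z^{1-1/p}\,d\mu\lesssim\Lambda^{(\KK-2)/2}\iint_Iz\,d\mu+s^{5/4}e^{-c_3\Lambda}.
\end{equation}
The left side is at most $\sum_\flat\int|f(\flat)|z^{1-1/p}d\Sigma$. Let $N^2=c_3\Lambda$. By Lemma \ref{lem:tail}, the region $|v|^2+|v_*|^2\ge N^2$ contributes the first term of \eqref{Kfine}.

On the remaining region put $w=|f|^{p/2}$ and $\epsilon=e^{-N^2}$. The inequality $A^{1/p}\le\epsilon+\epsilon^{-\bar p}A^{1/m}$, with $A=w(\flat)^2/z$, gives
\[
|f(\flat)|\,z^{1-1/p}\le\epsilon z+\epsilon^{-\bar p}\,w(\flat)^{2/m}z^{1-1/m}.
\]
In this region $|\flat|\le N$, so that $\mu(\flat)^{-2/m}\lesssim e^{N^2}$. By \eqref{key}, the region contributes at most a constant times
\begin{equation}\label{lowpart}
e^{-N^2}[z]+e^{(\bar p+1)N^2}[w]^{2/m}[z]^{1-1/m}.
\end{equation}
To estimate $[w]$, note that
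\[
\jv^2w+|Dw|\lesssim|f|^{p/2-1}\big(\jv^2|f|+|f|\,|\log|f||+|Df|\big).
\]
We have $Df=-Lf+y\Gamma(f,f)+4f/t$. So the last bracket is bounded in $L^\infty(I;L^2)$, by \eqref{rough} and Lemma \ref{lem:basic}. By H\"older's inequality, \eqref{rough} and \eqref{small},
\[
\int|f|^{p-2}\,d\mu\le\Big(\int f^2\,d\mu\Big)^{\frac2{p-2}}\Big(\int z\,d\mu\Big)^{\frac{p-4}{p-2}}\lesssim e^{-4\Lambda/\bar p}.
\]
Hence $[w]\lesssim e^{-2\Lambda/\bar p}$. By the choice of $c_3$ and \eqref{rough}, the quantity \eqref{lowpart} is at most $Cs^{5/4}e^{-c_3\Lambda}$. This proves \eqref{Kfine}.

\textbf{Step 4. The high norm.}
We use the second form of \eqref{eqh} and discard $\nu(F)\ge0$. As in \eqref{Dz},
\[
Dz\le\frac{p'}p\,z\log z+\frac{4\bar p}s\,z+\bar p\,z^{1-1/p}\big(|Kf|+y|\Gamma_+(f,f)|\big).
\]
By \eqref{gain} with $\eta=1$ and \eqref{rough}, the integral of the quadratic term is at most $Cs^{-4}s^{5/2}=Cs^{-3/2}$.

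For $0<X<1$ we have $X\log(1/X)\lesssim X^{1/p}$. Taking $X=ze^{-\Lambda/2}$ where $z<e^{\Lambda/2}$, we obtain everywhere
\[
z\log z\ge\frac\Lambda2z-Ce^{\Lambda/2}|f|.
\]
By \eqref{small}, the last term has integral $O(e^{-\Lambda/2})$. Thus \eqref{Greenineq} and \eqref{Kfine} give
\[
\int z(s+1)\,d\mu-\int z(s)\,d\mu\le\Big(-c\,s^{-5/4}\Lambda+\frac Cs+C\Lambda^{\frac{\KK-2}2}\Big)\iint_Iz\,d\mu+Cs^{-3/2}+Cs^{5/4}e^{-c_3\Lambda}.
\]
The damping $s^{-5/4}\Lambda$ is a multiple of $s^{\beta-5/4}$. We compare it with the other terms in the bracket.
\begin{itemize}
\item If $\KK\ge0$, it is of order $s^{-1/4}$, and the other terms are $O(s^{-1/2})$.
\item If $\KK<0$, then $\beta-\frac54>-1$ because $\beta>\frac25$, and the other terms are $O(s^{-1})$.
\end{itemize}
So the bracket is negative for large $t_0$. The last two terms are then at most $s^{-1/4}-(s+1)^{-1/4}$, after enlarging $t_0$ once more. This proves \eqref{induction} at time $s+1$.

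The solution is therefore global. The two estimates of the proposition follow from \eqref{rough} and \eqref{delta}, after translating time back.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:global}}]
Consider the map that sends a small $\varphi\in\NN$ to the orthogonal projection of $e^\varphi-1$ onto $\NN$ in $L^2(\mu_0)$. Its derivative at $0$ is the identity. Its second derivative is bounded near $0$, uniformly over the possible subspaces $\NN$. By the inverse function theorem, there is $\varphi_\infty\in\NN$ of norm at most $C\|h_0\|_{L^2(\mu_0)}$ with
\[
\iint(F_0-\mu_0e^{\varphi_\infty})\varphi\,dv\,dx=0\qquad(\varphi\in\NN).
\]
It is the only solution of these equations, because they characterize the critical points of a strictly convex function.

Put $\mu=F_\infty=\mu_0e^{\varphi_\infty}$ and $\tilde h_0=F_0/\mu-1=e^{-\varphi_\infty}(h_0+1-e^{\varphi_\infty})$. Then $\tilde h_0\perp\NN$ in $L^2(d\mu)$. Fix $q<p_0<p_1<p_2<\bar p$. If $\e$ is small, \eqref{mu} holds, and H\"older's inequality gives
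\[
\|\tilde h_0\|_{p_2}\lesssim\|h_0\|_{L^{\bar p}(\mu_0)},\qquad\|e^{\varphi_\infty}g\|_{L^q(\mu_0)}\lesssim\|g\|_{p_0}\quad\text{for all }g.
\]
Proposition \ref{prop:global} provides a global solution $F=\mu(1+\tilde h)$. Interpolating between its two estimates, we get the decay of $\|\tilde h(t)\|_{p_0}$. Since $(F-F_\infty)/\mu_0=e^{\varphi_\infty}\tilde h$, this is \eqref{decay}. Uniqueness is part of Theorem \ref{thm:local}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:CL}}]
Under the normalized Maxwellian flux, $u_\parallel$ is a standard planar Gaussian vector, and $u_\perp$ is the modulus of an independent one. By rotation invariance, \eqref{CLlaw} preserves this law. So it defines a wall law.

Let $\varphi=\mathbf a+\mathbf b(x)\cdot v+\mathbf c|v|^2\in\NN$. Where $0<r_\parallel(x)<2$, the vector $v_\parallel$ has a positive density given $u$ and $v_\perp$. Hence $\mathbf c=0$, and $\mathbf b_\parallel(x)=0$ at almost every such $x$. Since $n\cdot u$ and $n\cdot v$ have opposite signs, $\mathbf b(x)\cdot n(x)=0$ there as well. A nonzero rigid field vanishes at most on a line, so $\mathbf b=0$. Thus $\NN$ consists of the constants.
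\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:unbounded}}]
Define a decreasing involution $\mathcal J$ of $(0,\infty)$ by
\[
\int_0^{\mathcal J(r)}s^3e^{-s^2/2}\,ds=\int_r^\infty s^3e^{-s^2/2}\,ds.
\]
Let the wall send $u$ to $v=-\mathcal J(|u|)u/|u|$ at the same point. In polar coordinates one sees that this map preserves the Maxwellian flux. It sends $-v$ to $-u$, so it obeys reciprocity. The boundary condition reads
\[
F(t,x,v)/\mu_0(v)=F(t,x,u)/\mu_0(u).
\]

Suppose that $F$ exists as in the statement. Then $\nu(F)\le C\jv$. Take $(x,u)\in\gamma_+$ with $n\cdot u\ge|u|/2$ and $|u|\ge1$. The backward flight from $(x,u)$ lasts at least $1/|u|$. For $0<t<\min(T,1/|u|)$, dropping the gain term gives
\[
F(t,x,u)\ge e^{-Ct\langle u\rangle}\mu_0(u)e^{\epsilon|u|^2}\ge c\,\mu_0(u)e^{\epsilon|u|^2}.
\]
Since $|v|\le\mathcal J(1)$, it follows that $F(t,x,v)\ge c\,e^{\epsilon|u|^2}$. Letting $|u|$ be large, we see that the trace of $F$ exceeds any given number on a set of positive measure. But a bounded function has bounded traces. This is a contradiction.
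\end{proof}

\section{Appendix}

We use the invariance of $B\mu\mu_*\,d\omega\,dv_*\,dv$ under $v\leftrightarrow v_*$ and under $(v,v_*)\leftrightarrow(v',v_*')$. We also use that $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$ and $\langle v'\rangle\le\jv\langle v_*\rangle$. For fixed $v,v_*$, the image of $|\cos\theta|\,d\omega$ under either $\omega\mapsto v'$ or $\omega\mapsto v_*'$ is the uniform measure of mass $2\pi$ on the sphere with diameter $[v,v_*]$. So after bounding $B$ by $C|v-v_*|^{\KK}|\cos\theta|$, we may exchange $v'$ and $v_*'$.

\begin{lemma}\label{lem:basic}
For $q\ge1$, $r>2q$ and $k\ge0$ we have $\|\jv^k\Gamma_\pm(f,g)\|_q\le C_{q,r,k}\|f\|_r\|g\|_r$. Moreover,
\begin{equation}\label{Lbound}
\|\nu^{-1/2}Lf\|_2\lesssim\|f\|_\nu,\qquad\int_I\|\nu^{-1/2}\Gamma(f,f)\|_2^2\,dt\lesssim\int f^2f_*^2\,d\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
Jensen's inequality gives $|\Gamma_+(f,g)|^q\le\nu^{q-1}\iint B\mu_*|f_*'g'|^q\,d\omega\,dv_*$, and likewise for $\Gamma_-$. With $q=2$, the symmetries give \eqref{Lbound}. In general, with $k'=kq+q-1$, the symmetries and the Cauchy--Schwarz inequality give
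\[
\|\jv^k\Gamma_\pm(f,g)\|_q^{2q}\lesssim\int\nu\jv^{2k'}|f|^{2q}\,d\mu\ \int\nu\jv^{2k'}|g|^{2q}\,d\mu.
\]
Now apply H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:velocity}
Let $W=W(v)\ge0$, let $|e|=1$, and put $\psi(v)=(v\cdot e)^2\jv^{-2}$. For $\flat\in\{v_*,v',v_*'\}$,
\[
\iint B\mu_*^{1/2}\,W(\flat)^{2/m}\,d\omega\,dv_*\lesssim\jv\Big(\int_{\R^3}W\psi\,dv\Big)^{2/m}.
\]
\end{lemma}

\begin{proof}
It suffices to treat $\flat=v_*$ and $\flat=v'$. Let $d\mathfrak m=|\cos\theta|\,\mu_*^{1/2}\,d\omega\,dv_*$. Put $j=1$ if $\flat=v_*$, and $j=|v-v_*|\,|v'-v|$ if $\flat=v'$. We claim that
\begin{equation}\label{two}
\int j\,(W\psi)(\flat)\,d\mathfrak m\lesssim\int W\psi\,dv,\qquad\int\big(j\psi(\flat)\big)^{-1/4}\,d\mathfrak m\lesssim1.
\end{equation}
Both bounds are immediate for $\flat=v_*$.

Let $\flat=v'$. Write $v_*-v=r\omega+\zeta$ with $r\in\R$ and $\zeta\perp\omega$. Then $v'=v+r\omega$ and
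\[
j\,|\cos\theta|\,d\omega\,dv_*=r^2\,dr\,d\omega\,d\zeta=2\,dv'\,d\zeta.
\]
The integral of $\mu^{1/2}$ over any plane is bounded. This gives the first inequality in \eqref{two}.

When $v'$ is uniform on the sphere with diameter $[v,v_*]$, the component $v'\cdot e$ is uniform on an interval of length $|v-v_*|$. So the spherical averages of $|v'\cdot e|^{-3/4}$ and of $|v'-v|^{-3/4}\le|(v'-v)\cdot e|^{-3/4}$ are at most $C|v-v_*|^{-3/4}$. By H\"older's inequality, the same bound holds for the average of $|v'-v|^{-1/4}|v'\cdot e|^{-1/2}$. Therefore
\[
\int\big(j\psi(v')\big)^{-1/4}\,d\mathfrak m\lesssim\jv^{1/2}\int|v-v_*|^{-1}\langle v_*\rangle^{1/2}\mu_*^{1/2}\,dv_*\lesssim1.
\]

Finally, let $\KK'=\KK/(1-10/m)$. By \eqref{exponents}, $\KK'>-3$. We write
\[
|v-v_*|^{\KK}W^{2/m}=(j\psi W)^{\frac2m}\big((j\psi)^{-1/4}\big)^{\frac8m}\big(|v-v_*|^{\KK'}\big)^{1-\frac{10}m},
\]
with $W$ and $\psi$ evaluated at $\flat$. H\"older's inequality and \eqref{two} give the result, since the last factor contributes at most $C\jv^{\KK}\le C\jv$.
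\end{proof}

\begin{lemma}\label{lem:tail}
Let $p:I\to[2,\bar p]$ be measurable, let $z\ge0$ and $N\ge0$, and let $\flat\in\{v_*,v',v_*'\}$. Then
\[
\int_{|v|^2+|v_*|^2\ge N^2}|f(\flat)|\,z^{1-1/p}\,d\Sigma\lesssim(1+N)^{\KK-2}\iint_I(|f|^p+z)\,d\mu.
\]
\end{lemma}

\begin{proof}
Replace $B$ by $|v-v_*|^{\KK}|\cos\theta|$. It then suffices to treat $(\flat,\tilde\flat)=(v_*,v)$ and $(\flat,\tilde\flat)=(v',v_*')$. In both cases $\mu\mu_*=\mu(\flat)\mu(\tilde\flat)$. With $w=|f|^p$, we get
\[
\mu\mu_*|f(\flat)|z^{1-1/p}=(w\mu)(\flat)^{1/p}(z\mu)^{1-1/p}\mu_*^{1-1/p}\mu(\tilde\flat)^{1/p}\lesssim\big((w\mu)(\flat)+z\mu\big)\big(\mu_*\mu(\tilde\flat)\big)^{1/p}.
\]
The symmetry that exchanges $v$ with $\flat$ also exchanges $v_*$ with $\tilde\flat$, and it preserves the region of integration. So it is enough to show, uniformly in $v$, that
\begin{equation}\label{tailkernel}
\iint_{|v|^2+|v_*|^2\ge N^2}|v-v_*|^{\KK}|\cos\theta|\,\big(\mu_*\mu(\tilde\flat)\big)^{1/p}\,d\omega\,dv_*\lesssim(1+N)^{\KK-2}.
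\end{equation}
The surface integral of a fixed Gaussian over a sphere is bounded independently of the sphere. Hence $\int|\cos\theta|\,\mu(v_*')^{1/p}\,d\omega\lesssim\langle v-v_*\rangle^{-2}$. Also $\mu^{1/p}\mu_*^{1/(2p)}\lesssim\langle v-v_*\rangle^{-2}$. In both cases the left side of \eqref{tailkernel} is at most
\[
C\int_{|v|^2+|v_*|^2\ge N^2}|v-v_*|^{\KK}\langle v-v_*\rangle^{-2}\mu_*^{1/(2p)}\,dv_*.
\]
This is at most $C\jv^{\KK-2}$, which proves \eqref{tailkernel} when $|v|\ge N/2$. When $|v|<N/2$ we have $|v_*|\ge N/2$, and the integral is at most $Ce^{-cN^2}$.
\end{proof}

\end{document}
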